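\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmmain}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\el}{\mathfrak{e}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Ancient ovals of the flow by the square root of the Gauss curvature]
{Classification of ancient ovals of the flow by the square root of the Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact convex ancient solution of the flow by the square root of the Gauss curvature in $\R^3$ either lies in a slab, or is a contracting ball, or is an ancient oval which is unique up to similarity. In every higher dimension, the ball and one oval are the only solutions satisfying a weak non-collapsing condition. No symmetry is assumed.
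\end{abstract}

\maketitle

\section{Introduction}
We work in $\R^{n+1}$ with $n\ge2$. A convex body is called \emph{smooth} if its boundary is smooth and has positive Gauss curvature $\mathcal G$. Its support function $h$ is regarded both as a function on the unit sphere and as a $1$-homogeneous function. In terms of the outer normal,
\[1/\mathcal G=\sigma(h):=\det(\nabla^2h+hI).\]
We write $|K|$ for the volume of $K$ in its own dimension, and $\omega=|\Sp^{n-1}|$. The \emph{volume radius} of $K$ is the radius of a ball of volume $|K|$.

A family of smooth convex bodies $K_t$ moves by the power $\alpha>0$ of the Gauss curvature if its boundary has inner normal speed $\mathcal G^\alpha$. It is \emph{ancient} if it is defined for all sufficiently negative times. This paper is about $\alpha=1/2$, that is,
\begin{equation}\label{flow}
\partial_th=-\sigma(h)^{-1/2}.
\end{equation}
In $\R^3$ this is the flow of homogeneity one studied by Chow \cite{Chow85}.

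For the affine normal flow, $\alpha=1/(n+2)$, compact convex ancient solutions are ellipsoids. This is due to Loftin and Tsui \cite{LT}, and for curves to Chen \cite{Chen1} and Ivaki \cite{Iv}. Curves moving by smaller powers were classified by Choi and Sun \cite{CS}. For larger powers every solution contracts to a round point \cite{AGN,BCD}, but it may degenerate backwards in time. In the cases understood so far, degeneration forces the solution into a slab. Chen \cite{Chen2} showed that for $\alpha>1/2$ the only closed convex ancient curves that sweep out the plane are circles. Wang and Zhu \cite{WZ} recently classified the compact convex ancient solutions for $\alpha=1$ in all dimensions, and again only balls sweep out the whole space. For solutions in slabs and cylinders with $\alpha>1/2$, see also \cite{BCN,CCD,CCN}.

The power $1/2$ is critical: it is the largest one for which translating solutions are entire graphs \cite{Ur}. We show that the rigidity of balls fails at this power, and we determine what replaces it. The result is a counterpart of the uniqueness theorem of Angenent, Daskalopoulos and \v Se\v sum \cite{ADS} for the mean curvature flow. Here cylinders are stationary and the equation degenerates on them, so there is no shrinking cylinder about which to linearize.

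Let $\rho(K)$ be the least diameter of an orthogonal projection of $K$ onto a hyperplane. We call an ancient solution \emph{thick} if
\[\limsup_{t\to-\infty}\frac{\operatorname{inradius}(K_t)}{\rho(K_t)}>0 .\]
This concerns only one sequence of times, and does not restrict the length of $K_t$. Let $\beta=1.1996\ldots$ be the positive root of $\beta\tanh\beta=1$, and put
\[\kappa=\beta^2=1.439\ldots .\]

\begin{thmmain}
Up to rigid motions, time translations and parabolic rescalings, the flow \eqref{flow} has exactly two thick compact convex ancient solutions: the contracting ball and an ancient oval. The oval is $O(n)\times O(1)$-invariant and sweeps out $\R^{n+1}$. As $t\to-\infty$, its radius $W$ and its half-length $\ell$ satisfy
\begin{equation}\label{asymp}
W\sim b\,(\log|t|)^{\kappa/n},\qquad
\ell\sim\sqrt{n/b^{n}}\;|t|\,(\log|t|)^{(1-\kappa)/2},
\end{equation}
where $b>0$ is the scale parameter.

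In $\R^3$, every compact convex ancient solution that is not contained in a slab is thick. In particular, the ball and the oval are the only ones that sweep out $\R^3$.
\end{thmmain}

We do not classify the solutions in slabs, and for $n\ge3$ we do not prove that a solution sweeping out the whole space is thick.

The proof first shows that an elongated solution is almost a cylinder whose ends move at almost constant speed. Barriers then show that its cross-section follows the Gauss curvature flow of $\R^n$, with $\alpha=1$, on a logarithmic time scale. The relative error in volume is almost as small as $1/\log|t|$. Since $\kappa<3/2$, this is enough to make the \emph{absolute} distance from the cross-section to a ball tend to zero along a sequence of times. A reflection argument turns this into exact symmetry, and an intersection count gives uniqueness.

From now on, ancient solutions contract to the origin at time $0$. The letters $c,C$ denote positive constants that may change from line to line.

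\section{Harnack estimate}
In this section we consider $\partial_th=-f$, $f=\sigma(h)^{-\alpha}$, in $\R^d$, where $(d,\alpha)$ is $(n+1,1/2)$ or $(n,1)$. The second case is the \emph{Gauss curvature flow}. It decreases volume at the constant rate $\omega$.

\begin{proposition}[\cite{Chow91,An94}]\label{harnack}
For a solution starting at time $0$, the function $t^{\gamma}f(x,t)$ is non-decreasing in $t$, where $\gamma=\frac{(d-1)\alpha}{1+(d-1)\alpha}<1$.
\end{proposition}

Sending the initial time to $-\infty$ gives the following.

\begin{corollary}\label{concave}
The support function of an ancient solution is concave in $t$. In particular, $K_t\subset K_{\lambda t}\subset\lambda K_t$ for $\lambda\ge1$.
\end{corollary}

\begin{remark}\label{average}
We call $h$ a \emph{subsolution} if $\nabla^2h+hI>0$ and $\partial_th\le-\sigma(h)^{-\alpha}$. Since $\det^{-\alpha}$ is convex on positive matrices, averages of subsolutions are subsolutions.
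\end{remark}

The next two lemmas are uniform versions of known results; compare \cite{An00}, \cite{AGN} and \cite[Proposition 2.1]{WZ}.

\begin{lemma}\label{regular}
Suppose that solutions $h^i$ converge uniformly to $h$ on $[t_0,t_2]$, and that $h(\cdot,t_1)<h(\cdot,t_0)$ for some $t_1<t_2$. Then the convergence is locally smooth for $t\in(t_1,t_2)$, and $h$ is a smooth solution there.
\end{lemma}
\begin{proof}
Proposition \ref{harnack} bounds the speed from below by the past displacement and from above by the future displacement. Put $\mathfrak r=\nabla^2h^i+h^iI$. Concavity of the equation gives
\[\partial_t\tr\mathfrak r\le\alpha f\,(\mathfrak r^{-1})^{jk}\nabla_j\nabla_k\tr\mathfrak r+C-\alpha f\tr\mathfrak r\,\tr\mathfrak r^{-1}.\]
For $d\ge3$ we have $\tr\mathfrak r^{-1}\ge c(\tr\mathfrak r)^{1/(d-2)}$. Hence $\mathfrak r$ and $\mathfrak r^{-1}$ are locally bounded in time; for $d=2$ this is immediate. The Evans--Krylov and Schauder estimates finish the proof.
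\end{proof}

Let $\ecc(\Sigma)+1$ be the ratio of the circumradius of $\Sigma$ to its volume radius.

\begin{lemma}\label{round}
Let $\Sigma_\tau$ be a solution starting at $\tau=0$.
\begin{enumerate}
\item For all $\Lambda,\epsilon>0$ there is $q>0$ such that $\ecc(\Sigma_0)\le\Lambda$ and $|\Sigma_\tau|\le q|\Sigma_0|$ imply $\ecc(\Sigma_\tau)\le\epsilon$.
\item For the Gauss curvature flow there are $e_0,q_0\in(0,1/4)$ such that $\ecc(\Sigma_0)\le e_0$ and $q_0/2\le|\Sigma_\tau|/|\Sigma_0|\le2q_0$ imply $\ecc(\Sigma_\tau)\le\frac12\ecc(\Sigma_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $j=1/\alpha\in\{1,2\}$. Divide the power mean of $h$ of order $1-j$ by the volume radius, and maximize over the choice of origin. The logarithm of the result is the entropy $\mathcal E$. By \cite{AGN}, $\mathcal E$ is continuous and non-negative, and vanishes only for balls. It is bounded on a family of bodies exactly when $\ecc$ is, and on such a family the optimal origin has distance at least $c\diam\Sigma$ from the boundary. With this origin, let $v=f/h$, and let $\langle\cdot\rangle$ be the mean with respect to $h\sigma\,dx$. Differentiation gives
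\[d\cdot\frac{\mathrm d\mathcal E}{\mathrm d\log|\Sigma_\tau|}=\frac{\langle v^{j+1}\rangle}{\langle v^j\rangle\langle v\rangle}-1\ge0 .\]
If (1) fails, there are time slices with $c\le\mathcal E\le C$ for which the right side tends to zero. Multiply $v$ by a constant so that $\langle v^{j+1}\rangle=1$. Then $\langle v\rangle\to1$ and $\langle v^2\rangle\le1$, so $\langle|v^j-1|\rangle\to0$. The measure $v^jh\sigma\,dx$ is a multiple of $h^{1-j}dx$. After rescaling, a subsequence therefore converges to a body with $h>0$ whose surface area measure is a multiple of $h^{-j}dx$. This body is smooth \cite{Ca}. It is a ball by \cite{BCD}, or by \cite{GH} if $d=2$. This contradicts $\mathcal E\ge c$.

(2) Take a sequence of initial bodies with $e=\ecc(\Sigma_0)\to0$, $e>0$, whose circumscribed ball is the unit ball. Put $R=(1-n\tau)^{1/n}$ and $u=R-h\ge0$. The volume of $B_R\setminus\Sigma_\tau$ is constant in time and at most $Ce$. By Lemma \ref{regular}, $u\to0$ locally smoothly for $0<\tau<1/n$, and so $\int u\le C(\tau)e$. The function $u$ solves a linear parabolic equation whose coefficients converge. By the linear Harnack inequality, $u/e$ subconverges to a solution of
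\[v_\tau=R^{-n}(\Delta+n-1)v\]
with $|v|\le C(n)$ at $\tau=1/(2n)$. The part of $v$ in spherical harmonics of degree at least two is $O(R^{n+1})$. Thus $\ecc(\Sigma_\tau)\le(CR^n+o(1))e$, and it suffices to take $q_0$ small.
\end{proof}

\begin{corollary}\label{ball}
An ancient solution with $\liminf_{t\to-\infty}\ecc(K_t)<\infty$ is a contracting ball.
\end{corollary}
\begin{proof}
The circumradius tends to infinity by comparison with balls. So the volume tends to infinity along a sequence on which $\ecc$ is bounded. Apply Lemma \ref{round}(1).
\end{proof}

\section{Cylindrical setting}
For a solution of \eqref{flow} put
\[V=|K_t|,\qquad L=\diam K_t,\qquad\rho=\rho(K_t),\qquad\el=\log(L/\rho).\]
If $a_1\le\dots\le a_{n+1}$ are the semiaxes of the John ellipsoid, then the inradius, $\rho$ and $V/L$ are comparable to $a_1$, $a_n$ and $a_1\cdots a_n$, respectively.

Choose an axis and write points as $(y,z)\in\R^n\times\R$. The \emph{shadow} $\Omega_t$ is the projection of $K_t$ onto $\R^n$. It has volume $a(t)$ and volume radius $W(t)$. The body occupies the heights $-\ell_-\le z\le\ell_+$, and we put $c_\pm=-\ell_\pm'$. For an ancient solution, $c_\pm$ is non-decreasing and $|t|c_\pm\le\ell_\pm$.

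The slice at height $z$ has support function $H(\theta,z,t)$, $\theta\in\Sp^{n-1}$, volume $A(z,t)$ and volume radius $r(z,t)$. Thus $A=\omega r^n/n$, and $H$ and $r$ are concave in $z$. Put
\[F=-H_t,\qquad p=-H_z,\qquad g=-H_{zz},\qquad\sigma=\sigma(H).\]
The vector $(\theta,p)$ is normal to $\partial K_t$, and $F=-\partial_th((\theta,p),t)$. The area element is $\sigma\sqrt{1+p^2}\,d\theta\,dz$, and that of the Gauss image is $(1+p^2)^{-(n+1)/2}d\theta\,dp$. So \eqref{flow} becomes
\begin{equation}\label{slice}
F^2\sigma=g\,(1+p^2)^{-n/2},\qquad\text{that is,}\qquad F^2\sigma\,dz=(1+p^2)^{-n/2}dp .
\end{equation}
Subsolutions correspond to the inequality $\ge$. If $\Omega\supset\Omega_t$ is a convex body and $w(\theta)$ is its width in the direction $\theta$, then
\begin{equation}\label{basic}
\int w\sigma\,d\theta\le C|\Omega|,\qquad\iint|p|\sigma\,d\theta\,dz=2a,\qquad0\le\int\log\frac{\diam\Omega}{w}\,d\theta\le C .
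\end{equation}
The first follows from monotonicity of mixed volumes and the second is the projection formula. The third holds because $\Omega$ contains a segment of length $\diam\Omega$.

\begin{lemma}\label{crude}
Every solution of \eqref{flow} satisfies
\begin{equation}\label{super}
r_t^2r^{n-1}\le-r_{zz},\qquad(V')^2\le C(1+\el)V/L .
\end{equation}
Every ancient solution satisfies $VL\le C(1+\el)t^2$.
\end{lemma}
\begin{proof}
By \eqref{slice} and Minkowski's second inequality \cite{Sch},
\[A_t^2=\Big(\int F\sigma\Big)^2\le\omega\int g\sigma\le\omega\Big(-A_{zz}+\frac{n-1}{n}\frac{A_z^2}{A}\Big)=-\omega^2r^{n-1}r_{zz}.\]
This is the first inequality. For the second, take the axis along a diameter, so that $a\le(n+1)V/L$. By \eqref{slice} and \eqref{basic} with $\Omega=\Omega_t$,
\[(V')^2=\Big(\iint F\sigma\Big)^2\le\iint\Big(|p|+\frac wL\Big)\sigma\,d\theta\,dz\iint\frac{(1+p^2)^{-n/2}}{|p|+w/L}\,d\theta\,dp\le Ca(1+\el).\]
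For an ancient solution and $t<t'<0$, Corollary \ref{concave} gives $L(t')\ge L(t)t'/t$ and $\el(t')\le\el(t)+\log(t/t')$. Integrating the bound for $(\sqrt V)'$ over $[t,0]$ proves the last claim.
\end{proof}

In the rest of this section $K_t$ is ancient.

\begin{lemma}\label{volume}
Let $0<\epsilon<1/4$. Suppose that $s=\el(t_0)$ is large, put $E=\exp(s^\epsilon)$, and assume that the axis satisfies
\[\diam\Omega_{t_0}\le E\rho(t_0),\qquad a(t_0)\le E\,V(t_0)/L(t_0).\]
Let $A_\pm(t)$ be the volumes of the slices at distance $E^{-2}L(t)$ from the top and from the bottom of $K_t$. Then for $1/s\le t/t_0\le s$ the following equalities hold up to factors $1+O(s^{2\epsilon-1})$:
\begin{gather*}
\ell_++\ell_-=L,\qquad|t|c_\pm=\ell_\pm,\qquad VL=4\omega st^2,\\
A_\pm=\omega st^2/\ell_\pm^2,\qquad A(0,t)=\sqrt{A_+A_-}=V/L .
\end{gather*}
\end{lemma}
\begin{proof}
Put $\zeta=s^{\epsilon-1}$. We work in a window $s^{-m}\le t/t_0\le s^m$, where $m=m(\epsilon)$ is large and will be decreased finitely many times. By Corollary \ref{concave}, the quantities $L,\rho,V,a$ and $\diam\Omega_t$ vary there by at most a power of $s$. Hence $\ell_++\ell_-=L(1+O(e^{-s}))$ and $VL\le Cst^2$. Let $w$ be the width function of the largest shadow in the window. By \eqref{basic},
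\begin{equation}\label{logw}
\int\log(L/w)\,d\theta=\omega s\,(1+O(\zeta)).
\end{equation}

\emph{Step 1: the caps.} Consider the cap $\mathcal C=\{z>\ell_+-d\}$, where $d$ is $E^{-2}L$ or $2E^{-2}L$. By \eqref{basic},
\begin{equation}\label{small}
\iint_{\mathcal C}w\sigma\le s^{-10}V .
\end{equation}
Concavity of $H$ in $z$ shows that $p\ge-2w/L$ in $\mathcal C$, and that all points with $p>w/d$ lie in $\mathcal C$. Put $\Delta=|t|/s$ and $t^\pm=t\pm\Delta$. For $p\ge0$, the number $h((\theta,p),t)-p\ell_+(t)$ stays in a fixed interval of length $w(\theta)$. Concavity in time therefore gives
\begin{equation}\label{Fbounds}
c_+(t^-)\,p-w/\Delta\le F\le c_+(t^+)\,p+w/\Delta\qquad(p\ge0).
\end{equation}

Take $d=E^{-2}L$. Then $A_+=\iint_{\mathcal C}p\sigma$. We use \eqref{small} where $p<0$, and \eqref{slice}, \eqref{logw} and \eqref{Fbounds} where $p>w/d$. This gives
\[A_+\ge\frac{\omega s(1-C\zeta)}{(c_+(t^+)+d/\Delta)^2}-Cs^{-10}\frac VL .\]
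On the other hand, $A_+\le CV/L\le Cst^2/L^2$. The bottom cap is treated in the same way. It follows that $c_\pm$ is comparable to $L/|t|$, and that
\begin{equation}\label{Alower}
A_\pm\ge(1-C\zeta)\,\omega s/c_\pm(t^+)^2 .
\end{equation}
Thus $VL$ is comparable to $st^2$, and $V^2/t^2$ is comparable to $s\max_zA$. As $\max_zA$ decreases in time,
\begin{equation}\label{Vt}
V(t')/|t'|\le CV(t)/|t|\qquad\text{for }t'\ge t\text{ in the window}.
\end{equation}

Now take $d=2E^{-2}L$, and let $P=\iint_{\mathcal C}F\sigma$. The Cauchy--Schwarz inequality gives
\[P^2\le\iint_{\mathcal C}\Big(F+\frac{2w}\Delta\Big)\sigma\iint_{\mathcal C}\frac{F^2\sigma}{F+2w/\Delta}\le\Big(P+\frac{2s^{-9}V}{|t|}\Big)\frac{(1+C\zeta)\,\omega s}{c_+(t^-)} .\]
Here we used \eqref{slice}, \eqref{logw}, \eqref{small} and $F+2w/\Delta\ge c_+(t^-)\max(p,0)+w/\Delta$. Hence $P\le(1+C\zeta)\omega s/c_+(t^-)$.

\emph{Step 2: the middle.} Let $J$ be the interval between the two slices that define $A_\pm$. Let $\lambda(z)$ be the affine function equal to $r$ at the ends of $J$, and put
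\[B(t)=\max_J(r-\lambda)/\max r\in[0,1].\]
Then $\int_J(-r_{zz})\operatorname{dist}(z,\partial J)\,dz\le2B\max r$. On the interval $J'$ between the caps of height $2E^{-2}L$ we have $\int_{J'}dz/\operatorname{dist}(z,\partial J)\le Cs^\epsilon$. By \eqref{super} and the Cauchy--Schwarz inequality,
\[\int_{J'}(-A_t)\,dz\le C\big(Bs^\epsilon\max A\big)^{1/2}\le C\sqrt{B\zeta}\;V/|t| .\]

\emph{Step 3: two bounds for the volume.} Fix $t$, and write $c_\pm$ for $c_\pm(t^+)$. Integrate the bounds of Steps 1 and 2 for $-V'$ from $(1-3/s)t$ to $t/s$. The omitted time intervals contribute at most $CV/s$, by Corollary \ref{concave} and \eqref{Vt}. Since the speeds of the ends are non-decreasing,
\[V\le\omega s|t|\Big(\frac1{c_+}+\frac1{c_-}\Big)+CV\big(\zeta+\sqrt{\zeta B^*}\big),\qquad B^*=\sup_{[t,t/s]}B .\]
In the other direction, concavity of $r$ gives $\int_J(r^n-\lambda^n)\ge cBV$. Also, by \eqref{Alower} and $\ell_\pm\ge|t^+|c_\pm$,
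\begin{equation}\label{chain}
\frac\omega n\int_J\lambda^n\ge|J|\sqrt{A_+A_-}\ge(1-C\zeta)\,|t|(c_++c_-)\frac{\omega s}{c_+c_-}.
\end{equation}
The main terms of the two bounds agree. So $B\le C\zeta+C\sqrt{\zeta B^*}$. Starting from $B\le1$ and iterating $j$ times, we get $B\le C\zeta^{1-2^{-j}}$ on a smaller window. For large $j$ this is $O(\zeta')$, where $\zeta'=s^{2\epsilon-1}$.

Consequently every inequality used in \eqref{chain} is an equality up to a factor $1+O(\zeta')$. In this sense $\ell_\pm=|t|c_\pm$, $A_\pm=\omega s/c_\pm^2$ and $V=L\sqrt{A_+A_-}$. The first inequality in \eqref{chain} includes the inequality between the arithmetic and geometric means of the end values of $\lambda$. So $A_+/A_-$ and $\ell_+/\ell_-$ are $1+O(\sqrt{\zeta'})$. These differences enter $VL$ and $\lambda(0)$ only to second order, which gives the formulas for $VL$ and $A(0,t)$. Finally, $|t|$ and $\ell_\pm$ change by factors $1+O(1/s)$ between $t$ and $t^+$.
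\end{proof}

From now on $s=\log|t|$. We write $X\simeq Y$ if $X/Y=1+O(s^{\epsilon-1})$ as $t\to-\infty$, for every $\epsilon>0$. We call the solution \emph{elongated} if $\limsup_{t\to-\infty}\el=\infty$.

\begin{proposition}\label{cylinder}
An elongated solution has a fixed axis for which, with $\ell=(\ell_++\ell_-)/2$,
\[\ell_\pm\simeq\ell\simeq-|t|\ell',\qquad a\simeq V/L\simeq\omega st^2/\ell^2 .\]
Moreover $A(z,t)\simeq a$, uniformly for $z$ at distance at least $\ell/s$ from the ends, and $\log\diam\Omega_t=O(s^\epsilon)$ for every $\epsilon>0$.
\end{proposition}
\begin{proof}
Whenever $\el(t)$ is large, Lemma \ref{volume} applies with the axis along a diameter of $K_t$. For fixed $\Lambda>1$, it shows that $L/|t|$ and $V/L$ change by factors $1+O(\el^{2\epsilon-1})$ between $t$ and $\Lambda t$. The semiaxes satisfy $a_i(\Lambda t)\ge c\,a_i(t)$, so $\rho(\Lambda t)\le C\rho(t)$ with $C$ independent of $\Lambda$. For a suitable $\Lambda$ we obtain $\el(\Lambda t)\ge\el(t)+1$. Therefore $\el\ge cs$ for all early times.

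Summing the errors gives $\log(V/L)=O(s^\epsilon)$ for every $\epsilon>0$. For $t\le-1$ the bodies contain a fixed ball $B_{r_0}$ about the origin. So $\log\rho=O(s^\epsilon)$ as well. The formula for $VL$ now gives $\log L=s+O(s^\epsilon)$, and hence $\el\simeq s$.

Diameters at two times in $[2t,t]$ make an angle at most $C\rho/L$. These angles are summable, so the diameters have a limiting direction, which we take as the axis. For this axis $\log\diam\Omega_t=O(s^\epsilon)$, and Lemma \ref{volume} applies at all early times.

It remains to estimate $a$. Let $\Lambda=\exp(s^\epsilon)$ with $\epsilon$ small. Join a point $(y,z)\in K_t$ to the end of $K_{\Lambda t}$ on the other side of $\{z=0\}$. The segment crosses this hyperplane within distance $C\Lambda^{-1}\diam\Omega_{\Lambda t}\le r_0/s$ of $y$. Thus
\[a(t)\le(1+1/s)^nA(0,\Lambda t)\le(1+Cs^{2\epsilon-1})\,V(t)/L(t).\]
Since $A_\pm\le a$ and $\sqrt{A_+A_-}\simeq V/L$, we conclude that $A_\pm\simeq a\simeq V/L$. The remaining claims follow from Lemma \ref{volume} and the concavity of $r$.
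\end{proof}

\section{Evolution of the shadow}
In this section the solution is elongated and the axis is that of Proposition \ref{cylinder}. Fix $q\in(0,1)$ and a small $\epsilon>0$. For very negative $t_0$ and $t_0\le t\le-|t_0|^q$, put
\[s_0=\log|t_0|,\qquad a_0=a(t_0),\qquad\eta=s_0^{\epsilon-1},\qquad T(t)=\kappa\int_{t_0}^t\frac{|u|}{\ell(u)^2}\,du\le Ca_0 .\]
On this time interval, all relative errors in Proposition \ref{cylinder} are $o(\eta)$.

Define an even convex function $\varphi$ on $(-1,1)$ by
\[\varphi(0)=0,\qquad\varphi'(\xi)=\frac{\beta^3\sinh\beta\xi}{\cosh\beta\xi-\beta\xi\sinh\beta\xi}.\]
The choice of $\beta$ gives $\varphi'$ simple poles at $\pm1$. Direct computation shows that
\[\varphi''=(\kappa+\xi\varphi')^2,\qquad(\varphi')^2=\beta^2\tanh^2(\beta\xi)\,\varphi''\le\varphi'' .\]
Given $m=(1\pm\eta)\ell$ and a constant $\gamma\in[1/2,2]$, put $\delta=\gamma t^2/m^2$ and
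\[S(z,t)=\kappa\int_{t_0}^t\frac{\delta(u)}{|u|}\,du+\delta(t)\,\varphi\Big(\frac z{m(t)}\Big),\qquad|z|<m .\]
We have $\bar\delta:=\sup\delta\le Ca_0/s_0$ and $|t|\delta'/\delta=o(\eta)$. Since $0\le\varphi\le\xi\varphi'$, it follows that $S_t=(1+o(\eta))(\kappa+\xi\varphi')\delta/|t|$, where $\xi=z/m$. Therefore
\begin{equation}\label{clock}
S_t^2=(1+o(\eta))\,\gamma S_{zz},\qquad S_z^2\le\bar\delta S_{zz}.
\end{equation}
The slices of our barriers will be taken from a flow in $\R^n$, with $S$ as its clock.

\begin{lemma}\label{inner}
Let $m=(1-\eta)\ell$ and $t_1\le-|t_0|^q$. Let $\hat h(\theta,\tau)$, $0\le\tau\le\tau^*$, be a $C^2$ family of support functions with $k=-\hat h_\tau>0$ and
\begin{equation}\label{innercond}
(1-\eta)\gamma\,k\,\sigma(\hat h)\ge1+\bar\delta\max(k_\tau,0)/k .
\end{equation}
Suppose that, for $|z|<m$, we have $H>\hat h(\cdot,0)$ at time $t_0$ and $H>\hat h(\cdot,\tau^*)$ on $[t_0,t_1]$. Then $H>\hat h(\cdot,S)$ on $[t_0,t_1]$ wherever $S\le\tau^*$. The same holds with $r$ in place of $H$.
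\end{lemma}
\begin{proof}
Both $H$ and $r$ satisfy $F^2\sigma\le g$, by \eqref{slice} and \eqref{super}. The set $\{S\le\tau^*\}$ is compact, and a first contact has $t>t_0$ and $S<\tau^*$. Mark the quantities of $\hat h(\theta,S)$ with a tilde. At the contact $F\ge\tilde F>0$, $\sigma\ge\tilde\sigma$ and $g\le\tilde g$. But \eqref{clock} and \eqref{innercond} give
\[\tilde F^2\tilde\sigma=k^2\tilde\sigma S_t^2>kS_{zz}+k_\tau S_z^2=\tilde g,\]
a contradiction.
\end{proof}

\begin{proposition}\label{shadow}
Let $\Sigma_\tau$ be the Gauss curvature flow starting from $(1+1/s_0)\Omega_{t_0}$. For $t_0\le t\le-|t_0|^q$,
\begin{equation}\label{area}
a(t)=a_0-\omega T(t)+O(\eta a_0)=a_0(s/s_0)^\kappa+O(\eta a_0),
\end{equation}
and there is $\tau$ such that
\begin{equation}\label{inclusion}
\Omega_t\subset\Sigma_\tau,\qquad|\Sigma_\tau|\le a(t)+C\eta a_0 .
\end{equation}
Consequently \eqref{asymp} holds for some $b>0$.
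\end{proposition}
\begin{proof}
We first consider only times with $a(t)\ge q^2a_0$.

\emph{Lower bound.} Apply Lemma \ref{inner} to $r$, with $\gamma=1+2\eta$. For $\hat h$ take the ball of volume $(1-\eta)a_0-\omega\tau$, stopped when its volume is $q^2a_0/2$. Here $k\sigma(\hat h)=1$ and $\bar\delta k_\tau/k\le C/s_0$, so \eqref{innercond} holds. The other hypotheses follow from $A\simeq a$. At $z=0$ we obtain
\[a(t)\ge a_0-\omega T-C\eta a_0 .\]
This inequality is trivial if $S(0,t)>\tau^*$.

\emph{Upper bound.} Now take $m=(1+\eta)\ell$ and $\gamma=1-\eta$. On $K_t$ we have $1-|\xi|\ge\eta/3$, and so
\begin{equation}\label{Sbounds}
0\le S(z,t)-S(0,t)\le C\bar\delta\log s_0,\qquad|S_z|\le C\bar\delta/(\eta\ell).
\end{equation}
Let $\hat h$ be the support function of $\Sigma_\tau$, and let $k=-\hat h_\tau=1/\sigma(\hat h)$. By Proposition \ref{harnack}, $k_\tau\ge-k/\tau$. Comparison with balls shows that $\Omega_{t_0}$ lies in the interior of $\Sigma_\tau$ for $\tau\le\tau_*=(r_0/s_0)^n/(2n)$. Let $S_*$ be the maximum of $S(\cdot,t_0)$ on $K_{t_0}$. Define a positive, increasing, convex function $G$ by
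\[G'=\frac G{G+\bar\delta},\qquad G(S_*)=\tau_* .\]
We claim that $H<\tilde H:=\hat h(\theta,G(S))$. This holds at time $t_0$. By \eqref{clock},
\begin{gather*}
\tilde g\ge kG'S_{zz}\Big(1-\frac{\bar\delta G'}G\Big)=k(G')^2S_{zz},\\
\tilde F^2\tilde\sigma=k(G')^2S_t^2\le(1-\eta/2)\,\tilde g .
\end{gather*}
Until a first contact, $\Omega_t\subset\Sigma_{G(S(0,t))}$. By \eqref{Sbounds}, all the bodies $\Sigma_{G(S)}$ in use then have volume at least $q^2a_0/2$. Integrating the Harnack inequality up to extinction gives $\tau k\le C\diam\Omega_{t_0}$ for these bodies. Hence
\[|\tilde p|=kG'|S_z|\le\frac{C\diam\Omega_{t_0}}{\eta\ell}=o(\eta),\]
and so $\tilde F^2\tilde\sigma<\tilde g(1+\tilde p^2)^{-n/2}$. A first contact cannot occur at an end of $K_t$, where $H$ has infinite slope. Elsewhere it would give $p=\tilde p$, $F\le\tilde F$, $\sigma\le\tilde\sigma$ and $g\ge\tilde g$, contradicting \eqref{slice}. The claim follows.

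Thus $\Omega_t\subset\Sigma_\tau$ for $\tau=G(S(0,t))$. Since $G+\bar\delta\log(G/\tau_*)=S-S_*+\tau_*$ and $\log a_0=o(s_0^\epsilon)$, we have $\tau\ge T-C\eta a_0$. Therefore
\[a(t)\le|\Sigma_\tau|\le a_0-\omega T+C\eta a_0 .\]

The two bounds prove \eqref{inclusion} and the first equality in \eqref{area}. By Proposition \ref{cylinder}, $\omega T=(1+o(\eta))\,\kappa\int_s^{s_0}a\,ds'/s'$. Gronwall's inequality gives the second equality. As $q^\kappa>q^2$, the restriction $a\ge q^2a_0$ is never violated. Finally, take $q=1/2$. The errors are summable over dyadic values of $s_0$, so $a/s^\kappa$ has a finite positive limit. Together with $a\simeq\omega st^2/\ell^2$ and $a=\omega W^n/n$, this is \eqref{asymp}.
\end{proof}

For $x=(x',x_{n+1})$, let $h_0(x,t)=W|x'|+\ell|x_{n+1}|$. This is the support function of a round cylinder.

\begin{corollary}\label{roundshadow}
If the solution is also thick, then the circumradius of $\Omega_t$ is $\simeq W$, and $h/h_0\to1$ uniformly as $t\to-\infty$.
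\end{corollary}
\begin{proof}
Along a sequence $t\to-\infty$, the shadow contains a ball of radius $c\rho$ and has volume $a\simeq V/L\le C\rho^n$. So $\ecc(\Omega_t)$ is bounded along this sequence. By \eqref{inclusion} and Lemma \ref{round}(1), there are arbitrarily early times $t_0$ with $\ecc(\Omega_{t_0})\le e_0$.

Choose $q$ with $q^\kappa=q_0$, and define $t_j$ by $\log|t_j|=s_j=q^js_0$. As long as $s_j$ exceeds a fixed constant, \eqref{inclusion} and Lemma \ref{round}(2) give
\[\ecc(\Omega_{t_{j+1}})\le\tfrac12\ecc(\Omega_{t_j})+Cs_j^{\epsilon-1},\qquad\text{so}\qquad\ecc(\Omega_{t_j})\le2^{-j}e_0+2Cs_j^{\epsilon-1}.\]
For $t\in[t_j,t_{j+1}]$, compare the flow $\Sigma_\tau$ with the flow of the circumscribed ball of $\Sigma_0$. Their volumes differ by a constant. Letting $t_0\to-\infty$, we get $\ecc(\Omega_t)=O(s^{\epsilon-1})$ for all early $t$.

The same comparison shows that the circumcenter moves by $o(W)$ when $s$ is multiplied by $q$. Since $W$ decreases geometrically in these steps, the circumcenter of $\Omega_t$ has distance $o(W(t))$ from the origin. The last claim now follows from $A\simeq a$.
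\end{proof}

\begin{lemma}\label{absolute}
For a thick elongated solution there are times $t_j\to-\infty$, points $y_j\in\R^n$ and numbers $\lambda_j>0$ such that
\[|h(x,t_j)-y_j\cdot x'-h_0(x,t_j)|\le\lambda_jh_0(x,t_j),\qquad\lambda_jW(t_j)\to0 .\]
\end{lemma}
\begin{proof}
A convex subset of the unit ball of $\R^n$ that omits volume $v$ contains the concentric ball of radius $1-Cv^{2/(n+1)}$. By Proposition \ref{cylinder} and Corollary \ref{roundshadow}, the first assertion holds at every early time with $\lambda=s^{\epsilon-2/(n+1)}$. If $n\ge3$, then $\kappa<3/2\le2n/(n+1)$, and \eqref{asymp} gives $\lambda W\to0$.

For $n=2$ we must improve the exponent $2/3$. Fix an early $t_0$, let $R$ be the circumradius of $\Omega_{t_0}$, and use its circumcenter as the origin of the plane. The slices at $z=\pm(1-\eta)\ell$ have area at least $(1-\eta)\pi R^2$. The interior of their intersection contains a smooth convex body $\Gamma_0$ of area at least $(1-3\eta)\pi R^2$. By convexity, so does the interior of every slice between them.

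Let $\Gamma_\tau$ be the curve shortening flow of $\Gamma_0$, with radial function $\varrho$, and put $\tau_1=s_0^{-1/2}R^2$. The function $u=\sqrt{R^2-2\tau}-\varrho$ is non-negative. For $\tau\le\tau_1$ its integral is at most $C\eta R$, because the difference of areas is constant. Moreover,
\[\varrho_\tau=\frac{\varrho''}{\varrho^2+\varrho'^2}-\frac{\varrho'^2}{\varrho(\varrho^2+\varrho'^2)}-\frac1\varrho,\]
and $|\varrho'|\le CR$ by convexity. After scaling to $R=1$, the function $u$ therefore solves a uniformly parabolic linear equation with bounded coefficients. The local maximum principle \cite[Chapter VII]{Li} yields
\begin{equation}\label{dent}
u(\cdot,\tau_1)\le C\eta R^2/\sqrt{\tau_1}=Cs_0^{\epsilon-3/4}R .
\end{equation}

Let $h_\Gamma$ be the support function of $\Gamma_\tau$, continued after extinction as that of the limit point. We average it in time, in order to bound $k_\tau$ from above:
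\[\hat h(\theta,\tau)=\int_0^\infty h_\Gamma(\theta,\tau+\mu v)e^{-v}\,dv,\qquad\mu=s_0^{-3/4}R^2,\quad0\le\tau\le\tau^*=R^2/8 .\]
If $k_\Gamma$ is the curvature of $\Gamma_\tau$, then $k_\tau=(k-k_\Gamma)/\mu\le k/\mu$. The Cauchy--Schwarz inequality gives $k\sigma(\hat h)\ge(1-\exp(-s_0^{3/4}/4))^2$. So \eqref{innercond} holds with $\gamma=1+Cs_0^{-1/4}$.

Define $t_1$ by $T(t_1)=\tau_1$. By \eqref{area},
\[W(t_1)^2=R^2-2\tau_1+O(\eta R^2).\]
On $[t_0,t_1]$ the slices with $|z|<(1-\eta)\ell$ lie in $B_R$ and have area $(1-o(1))\pi R^2$. So they satisfy $H>\sqrt3R/2\ge\hat h(\cdot,\tau^*)$, and Lemma \ref{inner} applies. For $|z|\le(1-2\eta)\ell(t_1)$,
\[S(z,t_1)\le(1+Cs_0^{-1/4})\tau_1+C\bar\delta\log s_0\le\tau_1+C\mu .\]
By \eqref{dent} and comparison with an inscribed circle after time $\tau_1$, these slices of $K_{t_1}$ all contain the centered disk of radius $(1-Cs_0^{\epsilon-3/4})W(t_1)$. The circumradius of $\Omega_{t_1}$ is $\simeq W$. Hence the first assertion holds at $t_1$ with $\lambda=Cs_0^{\epsilon-3/4}$. Since $\kappa/2<3/4$, again $\lambda W\to0$.
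\end{proof}

\section{Symmetry and slabs}
We use Aleksandrov reflection for support functions, as in Chow and Gulliver \cite{CG}. Lemma \ref{absolute} gives the initial inequality only up to an error that does not vanish on the plane of reflection. We absorb this error by mixing the solution with a subsolution defined on a hemisphere.

\begin{proposition}\label{symmetry}
A thick elongated solution is rotationally symmetric about its axis.
\end{proposition}
\begin{proof}
Let $\bar h(|x'|,x_{n+1},t)$ be the average of $h$ over $O(n)$. By Remark \ref{average}, it is a subsolution. So the radius $\bar r(z,t)$ of the corresponding body of revolution satisfies
\[\bar r_t^2\bar r^{n-1}\ge-\bar r_{zz}(1+\bar r_z^2)^{-n/2}.\]
Fix a unit vector $u\in\R^n$. Let $\Phi$ be the linear map of $\R^n$ that multiplies $u$ by $b_1\ge1$ and fixes $u^\perp$. Put
\[\Psi(x')=\tfrac12|\Phi x'|+b_2\,x'\cdot u,\qquad\text{so that}\qquad\sigma(\Psi)=2^{1-n}b_1^2|\Phi\theta|^{-n-1}.\]
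Choose $b_1$ so large that $\frac12|\Phi\theta|\sigma(\Psi)\ge4$ for $0\le\theta\cdot u\le1/b_1$. This is possible because $|\Phi\theta|\le\sqrt2$ there. Then choose $b_2>0$ so large that
\[\Psi\sigma(\Psi)\ge4\qquad\text{whenever }\theta\cdot u\ge0 .\]

On the hemisphere $\mathcal H=\{x\in\Sp^n:x\cdot u\ge0\}$ define
\[h_M(x,t)=\bar h\big(\Psi(x'),x_{n+1}/2,t\big)\ge0 .\]
This function is continuous on $\mathcal H$ and smooth in its interior. In the slice description it corresponds to $H=\Psi(\theta)\bar r(2z,t)$, for which
\[F^2\sigma=\Psi^2\sigma(\Psi)\,\bar r_t^2\bar r^{n-1},\qquad g=-4\Psi\bar r_{zz},\qquad|p|=2\Psi|\bar r_z|\ge|\bar r_z| .\]
Hence $h_M$ is a subsolution in the interior of $\mathcal H$. By Corollary \ref{roundshadow}, there is a time $t_*$ such that
\begin{equation}\label{margin}
h_M\le h-\tfrac13h_0+CW\,x\cdot u\qquad\text{on }\mathcal H\times(-\infty,t_*].
\end{equation}

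Let $x^*$ be the reflection of $x$ in $u^\perp$. Take $t_j,y_j,\lambda_j$ from Lemma \ref{absolute}, and put $\mu_j=6\lambda_j$. We claim that on $\mathcal H\times[t_j,t_*]$,
\begin{equation}\label{reflect}
(1-\mu_j)h(x,t)+\mu_jh_M(x,t)\le h(x^*,t)+\big(2y_j\cdot u+C\mu_jW(t_j)\big)\,x\cdot u .
\end{equation}
The left side is a subsolution by Remark \ref{average}, and the right side is a solution. On $\partial\mathcal H$ we have $x=x^*$, and the inequality follows from \eqref{margin}. At time $t_j$ it follows from \eqref{margin} and
\[h(x)\le h(x^*)+2(y_j\cdot u)(x\cdot u)+2\lambda_jh_0 .\]
The comparison principle proves \eqref{reflect}.

Take $x=u$ and $t=t_*$ in \eqref{reflect}. We see that $y_j\cdot u$ is bounded below for every $u$, so a subsequence of $y_j$ converges to some $y$. As $\mu_jW(t_j)\to0$, we obtain
\[h(x,t)\le h(x^*,t)+2(y\cdot u)(x\cdot u)\qquad(x\cdot u\ge0,\ t\le t_*).\]
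Replacing $(u,x)$ by $(-u,x^*)$ gives the opposite inequality. So $K_t$ is symmetric in every hyperplane containing $\{y\}\times\R$. By uniqueness this persists up to extinction, which forces $y=0$.
\end{proof}

The next proposition is a slab dichotomy in the spirit of Wang \cite{Wa}. Its proof follows the scheme of \cite{WZ}: we locate the extinction point, and then sum the small increments of the thickness there.

\begin{proposition}\label{slab}
In $\R^3$, an ancient solution that is not thick lies in a slab.
\end{proposition}
\begin{proof}
We shall find an increasing sequence of convex bodies $Q_j\subset\R^d$, with $d=3$ or $2$. Let $w_j$ be the minimal width of $Q_j$, attained in the direction $\nu_j$, and let $D_j$ be its diameter. The sequence will satisfy $\epsilon_j:=w_j/D_j\to0$ and, for large $j$:
\begin{enumerate}
\item[(i)] $|Q_j|\ge c2^j$ and $|Q_{j+1}|\le C|Q_j|$;
\item[(ii)] the projection of $Q_j$ onto $\nu_j^\perp$ contains the ball of radius $2cD_j$ about the origin;
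\item[(iii)] $|(Q_{j+1}\setminus Q_j)\cap B_{cD_j}|\le\gamma_j|Q_j|$, where $\gamma_j=C(\epsilon_j^{1/2}+2^{-j/2})$.
\end{enumerate}
By (i), $Q_{j+1}\subset C(Q_j-Q_j)$. Consider any convex body between $Q_j$ and $2Q_{j+1}$. By (ii), its normals at points of $B_{cD_j}$ are within $C\epsilon_j$ of $\pm\nu_j$. We use this observation to prove (iii).

\emph{Case 1: the solution is not elongated.} Take $Q_j=K_{-2^j}$. Let $f=\sqrt{\mathcal G}$ and $I=\int_{\Sp^2}h^{-1}$. H\"older's inequality gives
\[I\le\Big(\int fh^{-2}\Big)^{2/3}\Big(\int hf^{-2}\Big)^{1/3}=(I')^{2/3}(3V)^{1/3}.\]
Integrating over $[t,0]$, we get $t^2I\le12V$. Since $I\ge c/L$ and $V\ge cL$, it follows that $V\ge c|t|$. With Corollary \ref{concave}, this proves (i).

By Lemma \ref{crude} we also have $I\le C/L$. Every limit of $K_t/L$ is a two-dimensional convex body in a plane through the origin. If the origin were on its relative boundary, the integral of the reciprocal of its support function would diverge. This is impossible by Fatou's lemma, so (ii) holds.

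For $-2^{j+1}\le t\le-2^j$, the surface $\partial K_t\cap B_{cD_j}$ has area at most $CD_j^2$ and total curvature at most $C\epsilon_j^2$. So it sweeps out volume at a rate at most $C\epsilon_jD_j$. As $t^2\le CVL\le Cw_jD_j^3$, this gives (iii).

\emph{Case 2: the solution is elongated.} Take $Q_j=\Omega_t$ with $\log|t|=2^j$. Since $a\simeq V/L$ and the solution is not thick, $\epsilon_j\to0$. Property (i) follows from \eqref{asymp}. By Proposition \ref{shadow}, $Q_j\subset\Sigma_\tau$, where $\Sigma$ is the curve shortening flow of $(1+2^{-j-1})Q_{j+1}$. Here $\tau$ is comparable to $|Q_j|$, and $|\Sigma_\tau\setminus Q_j|\le C2^{-j/2}|Q_j|$.

Compare $\Sigma$ with Grim Reapers of width $2w_{j+1}$. Each of its two ends advances by at least $c\tau/w_{j+1}-Cw_{j+1}\ge cD_{j+1}$. As $0\in\Sigma_\tau$, this proves (ii). Inside $B_{cD_j}$, the flow $\Sigma$ sweeps out area at a rate at most $C\epsilon_j$, which gives (iii).

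\emph{Conclusion.} With a suitable choice of signs, (i) and (ii) give $|\nu_{j+1}-\nu_j|\le C\epsilon_j$. Let $v$ be a unit vector with $v\cdot\nu_j\ge1/2$. The length of the chord of $Q_j$ parallel to $v$ is a concave function $\vartheta_j$ of the base point in $\nu_j^\perp$. By (ii), $\vartheta_j(0)$ is comparable to $w_j$. The chord lengths of $Q_j$ and $Q_{j+1}$ are $C\epsilon_j$-Lipschitz on the ball of radius $cD_j/2$. Thus (iii) implies
\[\vartheta_{j+1}(0)\le(1+C\gamma_j^{1/d})\,\vartheta_j(0).\]
For each fixed $i$ it follows that $w_{j+i}\le Cw_j$ for all large $j$, with $C$ independent of $i$. So $\log w_j=o(j)$, and by (i) the numbers $\epsilon_j$ decay geometrically. Then $\nu_j$ converges, and we may take its limit as $v$ for all large $j$. The product of the factors above converges, so $w_j$ is bounded. Hence the union of the $Q_j$ lies in a slab, and so does the solution.
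\end{proof}

\section{Proof of the main Theorem}
\begin{proof}
Let $K_t$ be a thick solution that is not a ball. By Corollary \ref{ball} it is elongated. By Propositions \ref{shadow} and \ref{symmetry} and Corollary \ref{roundshadow}, it is rotationally symmetric, satisfies \eqref{asymp} and sweeps out the whole space. The assertion about $\R^3$ is Proposition \ref{slab}. It remains to show that there is exactly one such solution.

\emph{Uniqueness.} Let $h$ and $\tilde h$ be two such solutions with the same axis. We allow $\tilde h$ to be rescaled, and translated in time and along the axis. The difference $v=h-\tilde h$ solves a linear parabolic equation on $\Sp^n$ with smooth coefficients. It depends only on $t$ and the polar angle $\psi\in[0,\pi]$. By the maximum principle, its number of sign changes in $\psi$ is non-increasing in time; this is Sturm's principle, compare \cite{Ang}.

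We claim that this number is at most two. By \eqref{asymp}, $\tilde W/W\to\chi$ and $\tilde\ell/\ell\to\chi^{-n/2}$ for some $\chi>0$. At $x=(\theta,\xi W/\ell)$, Corollary \ref{roundshadow} gives
\[v/W=(1-\chi)+(1-\chi^{-n/2})|\xi|+o(1+|\xi|).\]
Both $h$ and $\tilde h$ are convex in $\xi$, so the convergence is locally $C^1$ for $\xi\ne0$. If $\chi\ne1$, then $v$ has exactly two zeros at early times, and the claim follows. The case $\chi=1$ follows by approximation, since rescaling $\tilde h$ changes $\chi$.

Now consider the scale-invariant ratio
\[\mathcal R=\frac{h_{\psi\psi}+h}{h}\bigg|_{\psi=\pi/2}=\frac1{(W')^2W^n}.\]
It tends to $1$ at extinction \cite{AGN,BCD}. It tends to infinity as $t\to-\infty$, because $|W'|\le W/|t|$. So each solution has a time at which $\mathcal R=2$. After rescaling and translating $\tilde h$, we may therefore assume that
\[v=v_\psi=v_{\psi\psi}=0\qquad\text{at some point }(\pi/2,t_*).\]
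Solutions of \eqref{flow} are analytic in space \cite{Fr}. If $v(\cdot,t_*)\not\equiv0$, this zero has finite order $m\ge3$. By the equation for $v$, its parabolic Taylor expansion then begins with a heat polynomial of degree $m$. Such a polynomial has $m$ simple real zeros at negative times. So $v$ has at least three sign changes just before $t_*$, a contradiction.

Hence $v(\cdot,t_*)\equiv0$, and $h=\tilde h$ by forward and backward uniqueness \cite{LM}. Apply this to a solution and its mirror image in $\{z=0\}$. They have the same constant $b$ and the same extinction point and time, so they coincide. This gives the $O(1)$ symmetry.

\emph{Existence.} We take a limit of flows of long bodies, as White \cite{Wh} did for the mean curvature flow. Evolve the spheroid $|y|^2+z^2/j^2\le1$. The ratio $\ell/W$ starts at $j$ and tends to $1$. Rescale and shift time so that it first equals $2$ at $t=0$, and $W(0)=1$. For $t\le0$ we then have $\ell\ge2W\ge2$. Comparison with balls gives
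\[W\le C(1+|t|)^{2/(n+2)},\qquad\ell\ge c|t|^{2/(n+2)}.\]
On any bounded interval of negative times, \eqref{super} now gives $(V')^2\le C\log(2+V)$. So $V$ is bounded there, independently of $j$. The initial volume is at least $cj$, and hence the initial times tend to $-\infty$. By Proposition \ref{harnack}, a subsequence of the support functions converges locally uniformly on $(-\infty,0]$.

To see that the limit is smooth, fix $t'<0$. For small $c>0$ and all small $\epsilon>0$, the radius
\[W(t')+\epsilon\big(\ell(t')^2-z^2\big)-c\sqrt\epsilon\,(t-t')\]
satisfies $F^2\sigma<g(1+p^2)^{-n/2}$ on $[t',0]$. It is therefore an outer barrier for the approximating flows, uniformly in $j$. So $W$ is strictly decreasing in the limit. Since also $\ell\to\infty$ as $t\to-\infty$, for each $t$ there is an earlier $t'$ with $h(\cdot,t)<h(\cdot,t')$.

By Lemma \ref{regular}, the limit is a smooth ancient solution, which we continue up to extinction. It is rotationally symmetric, and $\ell\ge2W$ for $t\le0$. So it is thick and is not a ball.
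\end{proof}

\end{document}
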